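\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EB}{\mathbf{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Invariant measures for stochastic Burgers and Hamilton--Jacobi equations\\ in the whole space of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
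\maketitle

\begin{abstract}
Adapting the weak Feller method of Brze\'zniak, Motyl and Ondrej\'at, we construct space-time stationary solutions of randomly forced Hamilton--Jacobi equations in $\R^d$ with uniformly convex Hamiltonians. The dimension, the viscosity $\nu\ge0$, the mean slope and the strength of the noise are arbitrary. This proves, for such Hamiltonians, the existence part of a conjecture of Bakhtin and Khanin. For the Burgers and KPZ equations it settles the case $d\geq4$ left open by Dunlap and the inviscid case $d\ge2$, and shows that the roughness exponent is at most $2/3$ in every dimension.
\end{abstract}

\section{Introduction}

The Krylov--Bogoliubov procedure needs two ingredients in one and the same topology: tightness of the time averages of the law, and the Feller property. For a stochastic PDE in an unbounded domain, the norm topology of the natural phase space is usually too fine for the first of them. Maslowski and Seidler \cite{MS} observed that the weak topology can be used instead, and that the Feller property is then needed only along sequences. Brze\'zniak, Motyl and Ondrej\'at \cite{BMO} made this a working scheme, whose central step is the continuous dependence of solutions on weakly convergent data. They applied it to the 2D Navier--Stokes equations in Poincar\'e domains.

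Here we carry that scheme over to an equation which has no restoring force and is driven by a noise that does not decay at infinity, namely
\begin{equation}\label{HJ}
 dh=\big(\nu\Delta h+H(\nabla h)\big)\,dt+dW,\qquad x\in\R^d .
\end{equation}
The viscosity $\nu$ is non-negative and the Hamiltonian $H$ is convex. The Gaussian noise is white in time, and smooth and statistically homogeneous in space. For $H(p)=\frac12|p|^2$ this is the KPZ equation, and $u=-\nabla h$ solves the stochastic Burgers equation. The height $h$ drifts in time, so stationarity always refers to $h$ modulo constants.

On a torus the ergodic theory of such equations is well developed, see \cite{EKMS,IK,GIKP}. For the whole space, Bakhtin and Khanin \cite{BK} conjectured that for every $b\in\R^d$ there is, almost surely, a solution defined for all $t\in\R$ with $h(t,x)=b\cdot x+o(|x|)$. They also conjectured that it is unique up to a constant and attracting.

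For $d=1$ stationary solutions of the Burgers equation were constructed, for various kinds of forcing, in \cite{BCK,Ba,BL,DGR}; see also \cite{Li}, and \cite{DDGLR} for more general fluxes. Much less is known for $d\ge2$. If $d\ge3$, $\nu>0$, $H$ is quadratic and the noise is \emph{weak}, stationary solutions come from the linear stochastic heat equation, see \cite{MSZ,DGRZ} and, on the lattice, \cite{HKN}. For noise of arbitrary strength, the best result known to us is due to Dunlap \cite{Du}. It covers $\nu>0$, quadratic $H$ and $d\le3$, and rests on a bound for the second moment of the velocity. We know of no existence result for strong noise when $d\ge4$. Nor do we know of one for $d\geq2$ when $\nu=0$ or $H$ is not quadratic. There are related constructions by weak limits for lattice models \cite{DH,JR,GJR} and, for certain slopes, for time-independent media \cite{CS}.

Our aim is to treat all these cases at once. The main result, Theorem \ref{thm-main}, provides an invariant measure for every $d\ge1$, $\nu\ge0$ and $b\in\R^d$, whenever $H$ is uniformly convex of some order $m\ge2$ and grows polynomially. It also shows that \emph{every} invariant measure with slope $b$ satisfies
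\begin{equation}\label{tail}
 \mathbb P\big\{|h(x)-h(y)-b\cdot(x-y)|>\lambda\big\}\le
 \exp\Big(1-\frac{c\,\lambda^{m+1}}{\sigma^2|x-y|^m}\Big).
\end{equation}
Here $\sigma^2$ is the variance of $W(1,0)$, and $c>0$ depends only on the convexity constants of $H$. Corollary \ref{cor-global} deduces the almost sure existence of global solutions. We do not prove the uniqueness and attraction parts of the conjecture, and Hamiltonians of subquadratic growth are not covered.

Let us describe the proof. The phase space is the non-separable Banach space of continuous functions of linear growth. The role of weak convergence in \cite{BMO} is played by locally uniform convergence of bounded sequences. Theorem \ref{thm-cont} is the continuous dependence result for this convergence, and it yields the sequential Feller property.

The new ingredient is the a priori bound. We condition on the state of the system $t$ units of time ago. Whatever that state is, the conditional mean of $h$ is semiconvex with a constant that improves as $t$ grows, and $h$ differs from this mean by $O(\sqrt t)$. Choosing $t$ separately for each length scale bounds the second differences of $h$ from below, and a sum over dyadic scales gives \eqref{tail}.

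The tools in this argument are known. Invariance of the noise under shears is used in \cite{BCK,BD}. Balancing a curvature bound against fluctuations of size $\sqrt t$ is the source of the bound $3/4$ for the wandering exponent in \cite{NP,Me}. The dyadic sum is a one-sided form of Marchaud's inequality.

\begin{example}\label{ex-KPZ}
For the KPZ equation $m=2$, and \eqref{tail} says that increments over a distance $r$ are at most of order $(\sigma r)^{2/3}$. When $\nu=0$, the map $h\mapsto a^{-2/3}h(a^{4/3}t,ax)$ preserves the equation and $\sigma$. So $2/3$ is the only possible exponent in a bound that depends on the noise through $\sigma$ alone. For a fixed noise with short-range correlations the true exponent is expected to be smaller.
\end{example}

Section \ref{sec-prelim} fixes the notation, and Section \ref{sec-eq} contains the assumptions and the notion of solution. Continuous dependence is proved in Section \ref{sec-cont} and the a priori estimates in Section \ref{sec-apriori}. The main result is stated and proved in Section \ref{sec-inv}. Two approximation arguments are postponed to the appendices.

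\section{Preliminaries}\label{sec-prelim}

We write $\jb x=(1+|x|^2)^{1/2}$ and $a_\pm=\max(\pm a,0)$. The $L^q$ norm of a random variable is $\|\cdot\|_q$. The space $C(\R^d)$ carries the Polish topology of locally uniform convergence, and its subsets carry the induced Borel $\sigma$-field. Put
\[
 \|g\|=\sup_x\frac{|g(x)|}{\jb x},\qquad \Y=\{g\in C(\R^d):\|g\|<\infty\},\qquad \X=\{g\in\Y:g(0)=0\}.
\]
Let $\pi g=g-g(0)$ and $\tau_yg=\pi\big(g(\cdot+y)\big)$. A measure on $\X$ is \emph{homogeneous} if it is invariant under all the $\tau_y$. We say that $g$ has \emph{slope} $b$ if $g(x)-b\cdot x=o(|x|)$ as $|x|\to\infty$. The elements of $\X$ with slope $b$ form a Borel set $\X_b$.

\begin{definition}
A sequence $(g_n)\subset\Y$ is \emph{$bl$-convergent} (bounded and locally convergent) to $g$ if $\sup_n\|g_n\|<\infty$ and $g_n\to g$ locally uniformly.
\end{definition}

For a bounded sequence in $\X$ whose gradients are bounded in $L^q_{\rm loc}$ with $d<q<\infty$, this is the same as weak convergence of the velocities in $L^q_{\rm loc}$.

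We will use two classical results. The first is Gaussian concentration, see \cite[Section 7.1]{Le}. Let $Z$ be the supremum of countably many jointly Gaussian random variables, not necessarily centred, with variances at most $s^2$. If $Z<\infty$ a.s., then
\begin{equation}\label{Borell}
 \|Z-\E Z\|_q\le C_0\,s\sqrt q,\qquad q\ge1,
\end{equation}
where $C_0$ is an absolute constant.

The second is Kolmogorov's criterion, see \cite[Theorem 1.4.1]{Ku}. Let $[\,\cdot\,]_\beta$ be the $\beta$-H\"older seminorm on the closed unit ball. If $\xi$ is a continuous random field on this ball, $\chi\in(0,1)$ and $q>2d/\chi$, then
\begin{equation}\label{Kolm}
 \big\|[\xi]_{\chi/2}\big\|_q\le C(d,q,\chi)\,\sup_{x\ne y}\frac{\|\xi(x)-\xi(y)\|_q}{|x-y|^\chi}.
\end{equation}

\section{Stochastic Hamilton--Jacobi equations}\label{sec-eq}

The following hypotheses are in force in the rest of the paper.

\begin{assumption}\label{ass}\mbox{}
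\begin{description}
\item[(H.1)] The dimension $d\ge1$ and the viscosity $\nu\ge0$ are arbitrary.
\item[(H.2)] $H\in C^2(\R^d)$ and $H(0)=0$. There are $\kappa,C>0$ and $2\le m\le\bar m$ such that, for all $p,q\in\R^d$,
\[
 \tfrac12H(p)+\tfrac12H(q)-H\big(\tfrac{p+q}2\big)\ge\kappa|p-q|^m,\qquad H(p)\le C(1+|p|^{\bar m}).
\]
\item[(H.3)] $W$ is a centred Gaussian field with $\E\,W(t,x)W(s,y)=\min(t,s)R(x-y)$ for $t,s\ge0$, where $R\in C^\infty(\R^d)$ and $\sigma^2:=R(0)>0$.
\end{description}
\end{assumption}

No decay of $R$ is required. The condition $H(0)=0$ is only a normalisation. Every $H$ of polynomial growth with $D^2H\ge cI$, $c>0$, is covered with $m=2$. So is $H(p)=|p|^m$ for any $m\ge2$, by Clarkson's inequality. We set
\[
 \chi=\frac m{m+1},\qquad m'=\frac m{m-1},\qquad \ell=\frac{\bar m}{\bar m-1}.
\]

By (H.2), $H$ is convex and superlinear. Hence the Lagrangian $L(\alpha)=\sup_p\big(\alpha\cdot p-H(p)\big)$ is finite and convex, and
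\begin{equation}\label{L1}
 L(\alpha)\ge0,\qquad L(\alpha)\ge c|\alpha|^\ell-C .
\end{equation}
Moreover, there is $K=K(\kappa,m)$ such that
\begin{equation}\label{L2}
 L(\alpha+v)+L(\alpha-v)-2L(\alpha)\le K|v|^{m'},\qquad \alpha,v\in\R^d .
\end{equation}
Indeed, $L(\alpha+v)+L(\alpha-v)$ is the supremum over $p,q$ of $\alpha\cdot(p+q)+v\cdot(p-q)-H(p)-H(q)$. By (H.2) this is at most $2L(\alpha)+\sup_z(v\cdot z-2\kappa|z|^m)$.

The equation will be solved path by path. Let $\W$ consist of the functions $w$ on $\R\times\R^d$ that vanish for $t\le0$, have jointly continuous $x$-derivatives of all orders $\geq0$, and satisfy
\[
 [w]_{T,k}:=\max_{|j|\le k}\ \sup_{t\le T,\;x\in\R^d}\jb x^{-1/(2\bar m)}|\partial_x^jw(t,x)|<\infty\qquad\text{for all }T,k.
\]
We write $w_n\to w$ in $\W$ if $\sup_n[w_n]_{T,3}<\infty$ for each $T$, and the $x$-derivatives of order at most two converge locally uniformly. The time shift is $\theta_tw(s)=w(t+s)-w(t)$, $s\ge0$.

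By the Sobolev and Doob inequalities, $\sup_{t\le T}\|W(t)\|_{C^k(y+[0,1]^d)}$ has finite moments of all orders, and they do not depend on $y$. Summing high powers over $y\in\mathbb Z^d$ shows that $[W]_{T,k}$ has all moments. In particular $W\in\W$ almost surely.

Let $B$ be a $d$-dimensional Brownian motion on an auxiliary probability space, with expectation $\EB$. A \emph{control} is a bounded $\R^d$-valued process $\alpha$, progressively measurable for the filtration of $B$. Its trajectory from $x$ is
\[
 X_s=x+\int_0^s\alpha_r\,dr+\sqrt{2\nu}\,B_s .
\]
For $w\in\W$ put
\[
 N_t(x,\alpha;w)=w(t,x)+\EB\int_0^t(\alpha_s\cdot\nabla w+\nu\Delta w)(t-s,X_s)\,ds .
\]
If $\partial_tw$ is continuous on $[0,\infty)\times\R^d$ and grows at most linearly in $x$, then It\^o's formula gives
\begin{equation}\label{Nsmooth}
 N_t(x,\alpha;w)=\EB\int_0^t\partial_tw(t-s,X_s)\,ds .
\end{equation}
Thus $N_t$ is the mean potential collected along the trajectory.

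\begin{definition}\label{def-sol}
The solution of \eqref{HJ} with initial state $g\in\Y$ and force $w\in\W$ is
\[
 S_t(g,w)(x)=\sup_\alpha J_t(x,\alpha),\qquad
 J_t(x,\alpha)=N_t(x,\alpha;w)+\EB\Big[g(X_t)-\int_0^tL(\alpha_s)\,ds\Big].
\]
We write $S^{(\nu)}_t$ when the viscosity varies.
\end{definition}

For $\nu=0$ this is the Lax--Oleinik formula, and for $\nu>0$ it is the usual stochastic control formula. Theorem \ref{thm-cont} and Proposition \ref{prop-cocycle} will show that $S_t$ is the unique continuous extension of the classical solution operator.

The operator $S_t$ commutes with the addition of constants, and with simultaneous translations of $g$ and $w$. The controls bounded by $n$ form a separable subset of $L^2(ds\otimes d\mathbf P)$ on $[0,T]$, and $J_t(x,\cdot)$ is continuous on this set. So the supremum can be taken over one fixed countable family of controls, and $S$ is measurable in all its arguments.

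For $v\in\R^d$ the \emph{sheared force} is
\[
 w^v(t,x)=w(t,x+tv)-\int_0^tv\cdot\nabla w(s,x+sv)\,ds .
\]
It belongs to $\W$ and is a pathwise version of $\int_0^tw(ds,x+sv)$.

\begin{lemma}\label{lem-noise}\mbox{}
\begin{itemize}
\item[(a)] $N_t(x+tv,\alpha-v;w)=N_t(x,\alpha;w^v)$ for all $w\in\W$.
\item[(b)] $W^v$ has the same law as $W$.
\item[(c)] The random variables $N_t(x,\alpha;W)$ are jointly Gaussian and centred, with variances at most $\sigma^2t$.
\end{itemize}
\end{lemma}

The proof is given in Appendix \ref{app-noise}.

\section{The continuous dependence of the solutions on the initial state, the force and the viscosity}\label{sec-cont}

In this section the force is a fixed path. Constants may depend on $d$, $H$, $T$ and an upper bound for $\nu$.

\begin{lemma}\label{lem-bounds}
Let $g\in\Y$, $w\in\W$ and $0\le t\le T$. Put $\Lambda=1+\|g\|+[w]_{T,3}^{\bar m}$.
\begin{itemize}
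\item[(a)] $|S_t(g,w)(x)|\le C\Lambda^{\bar m}\jb x$. The supremum in Definition \ref{def-sol} may be restricted to controls with $\EB\int_0^tL(\alpha_s)\,ds\le C\Lambda^{\bar m}\jb x$.
\item[(b)] If $g$ has slope $b$, then so does $S_t(g,w)$.
\item[(c)] For $t>0$ the function $S_t(g,w)$ is locally Lipschitz, and $|\nabla S_t(g,w)(x)|\le Ct^{-1}\Lambda^{\bar m}\jb x$ a.e.
\end{itemize}
\end{lemma}

\begin{proof}
Write $A=\EB\int_0^tL(\alpha_s)\,ds$. By \eqref{L1} and the H\"older inequality,
\[
 \EB\sup_{s\le t}|X_s-x|\le C(1+A^{1/\ell}).
\]
For every $\delta>0$, the Young inequality gives
\begin{equation}\label{Young}
 [w]_{T,3}(1+|\alpha|)\jb y^{1/(2\bar m)}\le\delta|\alpha|^\ell+C_\delta\Lambda\jb y^{1/2},\qquad
 \Lambda A^{1/\ell}\le\delta A+C_\delta\Lambda^{\bar m}.
\end{equation}
The first of these inequalities implies
\begin{equation}\label{Jbounds}
\begin{aligned}
 J_t(x,\alpha)&\le\EB g(X_t)+C\Lambda\,\EB\sup_{s\le t}\jb{X_s}^{1/2}-\tfrac12A,\\
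 J_t(x,0)&\ge\EB g(x+\sqrt{2\nu}B_t)-C\Lambda\jb x^{1/2}.
\end{aligned}
\end{equation}
Since $|g(y)|\le\Lambda\jb y$, the second one then yields
\[
 J_t(x,\alpha)\le C\Lambda^{\bar m}\jb x-\tfrac14A,\qquad J_t(x,0)\ge-C\Lambda\jb x .
\]
This proves (a).

If $g$ has slope $b$, then $|g(y)-b\cdot y|\le\varepsilon|y|+C_\varepsilon$ for each $\varepsilon\in(0,1)$. Inserting this in \eqref{Jbounds} we get
\[
 |S_t(g,w)(x)-b\cdot x|\le\varepsilon|x|+C'\jb x^{1/2},
\]
with $C'$ independent of $x$. This proves (b).

For (c), let $0<|v|\le1$ and let $\alpha$ be a control as in (a). The trajectory of $\alpha-v$ from $x+tv$ is $X_s+(t-s)v$. It stays within $t|v|$ of $X_s$ and has the same end point. By the mean value theorem and \eqref{Young},
\[
 |N_t(x+tv,\alpha-v;w)-N_t(x,\alpha;w)|\le C|v|\Big(\Lambda\,\EB\sup_{s\le t}\jb{X_s}+A\Big)\le C|v|\Lambda^{\bar m}\jb x .
\]
With $e=v/|v|$, convexity, \eqref{L2} and $L\ge0$ give
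\[
 L(\alpha-v)-L(\alpha)\le|v|\big(L(\alpha-e)-L(\alpha)\big)\le|v|\big(L(\alpha)+K\big).
\]
Taking the supremum over $\alpha$, we obtain $S_t(g,w)(x+tv)\ge S_t(g,w)(x)-C|v|\Lambda^{\bar m}\jb x$. Exchanging the two points proves (c).
\end{proof}

\begin{theorem}\label{thm-cont}
Suppose that $(g_n)$ is $bl$-convergent to $g$, that $w_n\to w$ in $\W$, and that $\nu_n\to\nu$. Then
\[
 S^{(\nu_n)}_t(g_n,w_n)(x)\to S^{(\nu)}_t(g,w)(x)
\]
locally uniformly in $(t,x)\in[0,\infty)\times\R^d$, and the limit is continuous. For each $t$ the convergence holds in the $bl$ sense.
\end{theorem}

\begin{proof}
The bound on the norms is Lemma \ref{lem-bounds}(a). It is therefore enough to show that
\begin{equation}\label{seq}
 S^{(\nu_n)}_{t_n}(g_n,w_n)(x_n)\to S^{(\nu)}_t(g,w)(x)
\end{equation}
whenever $t_n\to t$ and $x_n\to x$. Fix $T>\sup_nt_n$.

Let $(\alpha^n)$ be any controls with $\sup_n\EB\int_0^T|\alpha^n_s|^\ell ds<\infty$. Let $X^n$ and $Y^n$ be the trajectories of $\alpha^n$ for the parameters $(x_n,\nu_n)$ and $(x,\nu)$ respectively. The variables $\sup_{s\le T}(|X^n_s|+|Y^n_s|)$ are bounded in $L^\ell$. As $\ell>1$, they are uniformly integrable. Also
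\[
 \sup_{s\le T}|X^n_s-Y^n_s|\to0\quad\text{and}\quad Y^n_{t_n}-Y^n_t\to0\qquad\text{in }L^1 .
\]
Hence $g_n(X^n_{t_n})-g(Y^n_t)$ tends to zero in probability. By the linear growth bound it tends to zero in $L^1$.

In the same way, for $|j|\le2$,
\[
 \EB\int_0^T\big|\partial_x^jw_n(t_n-s,X^n_s)-\partial_x^jw(t-s,Y^n_s)\big|^{\bar m}ds\to0 ,
\]
because the integrand is at most $C(\jb{X^n_s}+\jb{Y^n_s})^{1/2}$. Recall that the forces vanish at negative times. So, by the H\"older inequality, the terms $N$ of the two problems, evaluated at $\alpha^n$, differ by $o(1)$.

Now choose $\alpha^n$ to be $1/n$-optimal for one of the two problems, as in Lemma \ref{lem-bounds}(a), and set it to zero after the time horizon of that problem. Then use it in the other problem. Since $L\ge0$, the integral of $L$ increases by at most $L(0)|t_n-t|$. All other terms change by $o(1)$. Doing this in both directions proves \eqref{seq}.
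\end{proof}

\begin{prop}\label{prop-cocycle}
Let $g\in\Y$ and $w\in\W$. If $\nu>0$ and $g,w$ are smooth with compact support in $x$, then $S_t(g,w)$ is the classical solution. In general, $k=S_t(g,w)-w$ is a viscosity solution of
\[
 \partial_tk=\nu\Delta k+H(\nabla k+\nabla w)+\nu\Delta w,\qquad k(0)=g,
\]
and
\begin{equation}\label{cocycle}
 S_{t+s}(g,w)=S_s\big(S_t(g,w),\theta_tw\big),\qquad t,s\ge0.
\end{equation}
\end{prop}

This is standard for smooth data and extends by Theorem \ref{thm-cont}; see Appendix \ref{app-smooth}.

\section{A priori estimates}\label{sec-apriori}

For a bounded Borel function $\varphi$ on $\X$ we define
\begin{equation}\label{semigroup}
 P_t\varphi(g)=\E\,\varphi\big(\pi S_t(g,W)\big),\qquad g\in\X,\ t\ge0 .
\end{equation}
The shifted noise $\theta_tW$ has the law of $W$ and is independent of $W$ up to time $t$. By \eqref{cocycle}, the process $\pi S_t(g,W)$ is therefore Markov, and $P_{t+s}=P_tP_s$.

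We denote second differences by
\[
 \delta_rf(x)=f(x+r)+f(x-r)-2f(x),\qquad x,r\in\R^d.
\]
The point of the next result is that its constants do not depend on the initial state.

\begin{prop}\label{prop-window}
Let $g\in\Y$, $t>0$ and $G(x)=\E\,S_t(g,W)(x)$. Then, for all $x,r\in\R^d$ and $q\ge1$,
\begin{align}
 \|S_t(g,W)(x)-G(x)\|_q&\le C_0\,\sigma\sqrt{qt},\label{conc}\\
 \delta_rG(x)&\ge-K|r|^{m'}t^{1-m'}.\label{semiconv}
\end{align}
\end{prop}

\begin{proof}
By Lemma \ref{lem-noise}(c), $S_t(g,W)(x)$ is the supremum of countably many jointly Gaussian variables with variances at most $\sigma^2t$. It is finite by Lemma \ref{lem-bounds}. So \eqref{conc} follows from \eqref{Borell}.

Next fix $x$, put $v=r/t$, and define
\[
 \Phi_v(w)=\sup_\alpha\Big\{N_t(x,\alpha;w)+\EB\Big[g(X_t)-\int_0^tL(\alpha_s-v)\,ds\Big]\Big\},
\]
where $X$ is the trajectory of $\alpha$ from $x$. The map $\alpha\mapsto\alpha-v$ is a bijection of the set of controls. The trajectory of $\alpha-v$ from $x+r$ also ends at $X_t$. Hence Lemma \ref{lem-noise}(a) gives $S_t(g,w)(x+r)=\Phi_v(w^v)$. By Lemma \ref{lem-noise}(b), applied to $v$ and to $-v$,
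\[
 G(x\pm r)=\E\,\Phi_{\pm v}(W).
\]
Both expectations now involve the same noise. Using one and the same control in $\Phi_v$ and $\Phi_{-v}$, we infer from \eqref{L2} that
\[
 \Phi_v(w)+\Phi_{-v}(w)\ge2S_t(g,w)(x)-Kt|v|^{m'},\qquad w\in\W .
\]
Taking expectations proves \eqref{semiconv}.
\end{proof}

\begin{theorem}\label{thm-rough}
Let $b\in\R^d$ and let $h$ be one of the following random functions:
\begin{itemize}
\item[(i)] $h=\pi S_T(g_b,W)$, where $g_b(x)=b\cdot x$ and $T>0$;
\item[(ii)] a random element of $\X_b$ whose law is invariant for $(P_t)$.
\end{itemize}
Then, with a constant $C_1$ depending only on $\kappa$ and $m$,
\begin{equation}\label{moments}
 \|h(x+r)-h(x)-b\cdot r\|_q\le C_1\big(\sigma^2q\,|r|^m\big)^{1/(m+1)},\qquad x,r\in\R^d,\ q\ge1 .
\end{equation}
\end{theorem}

\begin{proof}
Fix $q$ and write $a(r)=(\sigma^2q|r|^m)^{1/(m+1)}$.

\medskip\noindent\textbf{Step 1.} We claim that
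\begin{equation}\label{second}
 \big\|(\delta_rh(x))_-\big\|_q\le(K+4C_0)\,a(r),\qquad x\in\R^d,\ r\ne0.
\end{equation}
Choose $t=a(r)^2/(\sigma^2q)$. For this value,
\[
 \sigma\sqrt{qt}=|r|^{m'}t^{1-m'}=a(r).
\]
Suppose first that we are in case (ii), or in case (i) with $t\le T$. Then $h$ has the law of $\pi S_t(g,W)$ for some random $g\in\X$ independent of $W$. This follows from invariance in case (ii) and from \eqref{cocycle} in case (i).

We condition on $g$ and write $S_t(g,W)=G+(S_t(g,W)-G)$. By \eqref{semiconv}, the second difference of $G$ is at least $-Ka(r)$. By \eqref{conc}, the second difference of the remainder has conditional $L^q$ norm at most $4C_0a(r)$. Neither bound depends on $g$, so \eqref{second} follows.

It remains to consider case (i) with $t>T$. Since the law of $W$ is translation invariant, $\E\,S_T(g_b,W)(x)-b\cdot x$ does not depend on $x$. The mean of $\delta_rh(x)$ is therefore zero, and \eqref{conc} gives
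\[
 \|\delta_rh(x)\|_q\le4C_0\sigma\sqrt{qT}\le4C_0a(r).
\]

\medskip\noindent\textbf{Step 2.} Put $D_x(r)=h(x+r)-h(x)-b\cdot r$. Then $D_x(2r)-2D_x(r)=\delta_rh(x+r)$. Iterating this identity, we get
\[
 D_x(r)=2^{-n}D_x(2^nr)-\sum_{j=0}^{n-1}2^{-j-1}\,\delta_{2^jr}h(x+2^jr).
\]
Almost surely $h$ has slope $b$; in case (i) this is Lemma \ref{lem-bounds}(b). So the first term on the right tends to zero as $n\to\infty$, and
\[
 D_x(r)_+\le\sum_{j\ge0}2^{-j-1}\big(\delta_{2^jr}h(x+2^jr)\big)_- .
\]
We have $a(2^jr)=2^{j\chi}a(r)$ with $\chi<1$. Hence \eqref{second} gives
\[
 \|D_x(r)_+\|_q\le(K+4C_0)\,a(r)\sum_{j\ge0}2^{-j-1+j\chi},
\]
and the series converges. Finally, $-D_x(r)=D_{x+r}(-r)$, so the negative part obeys the same bound.
\end{proof}

To turn \eqref{moments} into compactness, fix $\gamma\in(\chi,1)$ and define
\[
 \N(g)=\sum_{j\ge0}2^{-j\gamma}\big[(g-g_b)(2^j\,\cdot\,)\big]_{\chi/2},\qquad g\in C(\R^d),\ g(0)=0 .
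\]
This functional is lower semicontinuous, and
\begin{equation}\label{growth}
 |g(x)-b\cdot x|\le2\N(g)\jb x^\gamma .
\end{equation}
By the Arzel\`a--Ascoli Theorem, the sets $\{\N\le\rho\}$ are compact in $C(\R^d)$. By \eqref{growth}, they are bounded in $\X$ and contained in $\X_b$.

\begin{cor}\label{cor-N}
For $h$ as in Theorem \ref{thm-rough} and $q\ge1$ we have $\|\N(h)\|_q\le C(d,q,\gamma,\kappa,m,\sigma)$.
\end{cor}

\begin{proof}
We may assume that $q>2d/\chi$. By \eqref{moments} and \eqref{Kolm}, the $j$-th seminorm in $\N(h)$ has $L^q$ norm at most $C2^{j\chi}$. Since $\gamma>\chi$, the series converges in $L^q$.
\end{proof}

\section{Existence of invariant measures}\label{sec-inv}

The next two statements are the counterparts of the $bw$-Feller property of \cite{BMO} and of the limit passage in \cite[Proposition 3.1]{MS}.

\begin{prop}\label{prop-Feller}
Let $\varphi:\X\to\R$ be bounded, Borel and sequentially $bl$-continuous. If $(g_n)\subset\X$ is $bl$-convergent to $g$ and $\nu_n\to\nu$, then
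\[
 P^{(\nu_n)}_t\varphi(g_n)\to P^{(\nu)}_t\varphi(g),\qquad t\ge0 .
\]
In particular, $P_t\varphi$ is sequentially $bl$-continuous.
\end{prop}

\begin{proof}
By Theorem \ref{thm-cont}, the sequence $\pi S_t^{(\nu_n)}(g_n,W)$ is almost surely $bl$-convergent to $\pi S_t^{(\nu)}(g,W)$. The assertion follows by dominated convergence.
\end{proof}

\begin{lemma}\label{lem-limit}
Let $\nu_n\to\nu$, and let $\mu_n$ be probability measures on $\X$ with $\sup_n\int\N\,d\mu_n<\infty$. Then a subsequence of $(\mu_n)$ converges weakly on $C(\R^d)$ to a probability measure $\mu$ with $\mu(\X_b)=1$. Along this subsequence,
\[
 \int P_t^{(\nu_n)}\varphi\,d\mu_n\to\int P_t^{(\nu)}\varphi\,d\mu
\]
for every $t\ge0$ and every bounded continuous function $\varphi$ on $C(\R^d)$.
\end{lemma}

\begin{proof}
The laws of the pair $(g,\N(g))$ under $\mu_n$ are tight on the Polish space $C(\R^d)\times[0,\infty)$. We apply the Prokhorov and Skorokhod Theorems. Along a subsequence, there are random functions $\tilde g_n$ with laws $\mu_n$ such that, almost surely, $\tilde g_n\to\tilde g$ locally uniformly and $\N(\tilde g_n)$ has a finite limit.

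By lower semicontinuity and \eqref{growth}, almost surely $\tilde g\in\X_b$ and $(\tilde g_n)$ is $bl$-convergent to $\tilde g$. Let $\mu$ be the law of $\tilde g$. The restriction of $\varphi$ to $\X$ is sequentially $bl$-continuous. So Proposition \ref{prop-Feller} and dominated convergence complete the proof.
\end{proof}

Let $\mathcal I_b^\nu$ be the set of homogeneous probability measures $\mu$ on $\X$ such that $\mu(\X_b)=1$ and $P_t^*\mu=\mu$ for all $t\ge0$. We can now state our main result.

\begin{theorem}\label{thm-main}
Let Assumption \ref{ass} hold and let $b\in\R^d$.
\begin{itemize}
\item[(1)] The set $\mathcal I_b^\nu$ is not empty. It contains an ergodic measure, that is, an extreme point of the set of all homogeneous invariant probability measures on $\X$.
\item[(2)] Let $h$ be a random element of $\X_b$ with an invariant law. Then \eqref{tail} holds with $c=c(\kappa,m)>0$. Almost surely,
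\[
 h(x)=b\cdot x+O(|x|^\gamma)\quad\text{as }|x|\to\infty,\qquad\text{for every }\gamma>\frac m{m+1}.
\]
Moreover, $h$ is locally Lipschitz and $\|\nabla h\|_{L^\infty(|x|\le1)}$ has finite moments of all orders.
\item[(3)] If $\nu_n\to0$ and $\mu_n\in\mathcal I_b^{\nu_n}$, then a subsequence of $(\mu_n)$ converges weakly to an element of $\mathcal I_b^0$.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Ad (1).} Put
\[
 \mu_n=\frac1n\int_0^nP_t^*\delta_{g_b}\,dt .
\]
By Corollary \ref{cor-N} in case (i), $\sup_n\int\N\,d\mu_n<\infty$. Let $\mu$ be the limit given by Lemma \ref{lem-limit} with $\nu_n=\nu$. For a bounded continuous $\varphi$ on $C(\R^d)$, the semigroup property gives
\[
 \Big|\int(P_t\varphi-\varphi)\,d\mu_n\Big|\le\frac{2t}n\sup|\varphi| .
\]
Letting $n\to\infty$ we find that $\int P_t\varphi\,d\mu=\int\varphi\,d\mu$. Thus $\mu$ is invariant.

Since $\tau_yg_b=g_b$ and the law of $W$ is translation invariant, each $\mu_n$ is homogeneous. The maps $\tau_y$ are continuous on $C(\R^d)$, so $\mu$ is homogeneous too. Hence $\mu\in\mathcal I_b^\nu$.

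By Corollary \ref{cor-N} in case (ii) and Lemma \ref{lem-limit}, the convex set $\mathcal I_b^\nu$ is weakly compact. By the Krein--Milman Theorem it has an extreme point. If this point is a proper convex combination of two homogeneous invariant measures, then both are concentrated on $\X_b$. They therefore belong to $\mathcal I_b^\nu$ and coincide.

\medskip\noindent\textbf{Ad (2).} Put $q=(\lambda/(eC_1))^{m+1}/(\sigma^2|x-y|^m)$. If $q\ge1$, then \eqref{moments} and the Chebyshev inequality bound the probability in \eqref{tail} by $e^{-q}$. If $q<1$, it is trivially at most $e^{1-q}$. This proves \eqref{tail}.

The growth bound follows from Corollary \ref{cor-N} and \eqref{growth}, since $\gamma\in(\chi,1)$ was arbitrary. Finally, $h$ has the law of $\pi S_1(h',W)$, where $h'$ is a copy of $h$ independent of $W$. Both $\|h'\|$ and $[W]_{1,3}$ have all moments, so the last claim follows from Lemma \ref{lem-bounds}(c).

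\medskip\noindent\textbf{Ad (3).} The constant in Corollary \ref{cor-N} does not depend on the viscosity, so Lemma \ref{lem-limit} applies. It allows us to pass to the limit in the identity $\int P_t^{(\nu_n)}\varphi\,d\mu_n=\int\varphi\,d\mu_n$. Homogeneity is preserved as in (1).
\end{proof}

To formulate the consequence for global solutions, extend $W$ to a two-sided Wiener process in time. A \emph{global solution} is a family $h(t)\in\Y$, $t\in\R$, such that $h(t+s)=S_s(h(t),\theta_tW)$ for all $t\in\R$ and $s\ge0$.

\begin{cor}\label{cor-global}
Let Assumption \ref{ass} hold and let $b\in\R^d$. For almost every realisation of $W$, equation \eqref{HJ} has a global solution with slope $b$ at all times. On an extension of the probability space, it can be chosen so that $\nabla h$ is stationary in time and space.
\end{cor}

\begin{proof}
Take $\mu\in\mathcal I_b^\nu$. Let $w_n$ be independent copies of $W|_{[0,1]}$. Let $g_0$ have law $\mu$ and be independent of them, and put $g_{n+1}=\pi S_1(g_n,w_n)$. The sequence $(g_n,w_n)_{n\ge0}$ is stationary, so by the Kolmogorov Extension Theorem it extends to $n\in\mathbb Z$. Concatenating the $w_n$ gives a two-sided copy of $W$.

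Choose random constants $c_n$ so that $h(n)=g_n+c_n$ satisfies $h(n+1)=S_1(h(n),w_n)$, and put $h(n+s)=S_s(h(n),w_n)$ for $0\le s\le1$. By \eqref{cocycle}, $h$ is a global solution. By Lemma \ref{lem-bounds}(b), it has slope $b$ at all times. Stationarity follows from the Markov property, because $\mu$ is invariant and homogeneous.

For almost every $W$, the conditional law of $h$ given $W$ is concentrated on global solutions with slope $b$. In particular, such solutions exist.
\end{proof}

\begin{remark}
We do not know whether the stationary solution in Corollary \ref{cor-global} is a function of the noise alone. This would follow from the uniqueness part of the conjecture in \cite{BK}.
\end{remark}

\appendix

\section{Proof of Lemma \ref{lem-noise}}\label{app-noise}

For $w\in\W$ and $\varepsilon>0$ put $w_\varepsilon(t)=\varepsilon^{-1}\int_{t-\varepsilon}^tw(s)\,ds$. Then $w_\varepsilon$ is continuously differentiable in time, and
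\begin{equation}\label{shearsmooth}
 (w_\varepsilon)^v(t,x)=\int_0^t\partial_tw_\varepsilon(s,x+sv)\,ds .
\end{equation}
As $\varepsilon\to0$, we have $w_\varepsilon\to w$ and $(w_\varepsilon)^v\to w^v$ in $\W$. For a fixed control, $N_t$ is continuous along such sequences, by dominated convergence.

The trajectory of $\alpha-v$ from $x+tv$ is $X_s+(t-s)v$. By \eqref{Nsmooth} and \eqref{shearsmooth}, both sides of (a) for the force $w_\varepsilon$ are equal to
\[
 \EB\int_0^t\partial_tw_\varepsilon\big(t-s,X_s+(t-s)v\big)\,ds .
\]
Letting $\varepsilon\to0$ proves (a).

The field $\partial_tW_\varepsilon$ is centred Gaussian, with covariance
\[
 \E\,\partial_tW_\varepsilon(s,x)\,\partial_tW_\varepsilon(s',y)=\rho_\varepsilon(s,s')R(x-y),
\]
where $\rho_\varepsilon(s,s')$ is $\varepsilon^{-2}$ times the length of $[s-\varepsilon,s]\cap[s'-\varepsilon,s']\cap[0,\infty)$. This kernel is non-negative and vanishes for $|s-s'|>\varepsilon$. Its integral in $s'$ is at most $1$, with equality when $s\ge\varepsilon$.

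By \eqref{shearsmooth}, $(W_\varepsilon)^v$ is a centred Gaussian field whose covariance at $(t,x)$ and $(t',y)$ is
\[
 \int_0^t\!\int_0^{t'}\rho_\varepsilon(s,s')\,R\big(x-y+(s-s')v\big)\,ds'\,ds .
\]
This tends to $\min(t,t')R(x-y)$ as $\varepsilon\to0$. By \eqref{Nsmooth}, the variables $N_t(x,\alpha;W_\varepsilon)$ are jointly Gaussian and centred. Since $|R|\le\sigma^2$, their variances are at most
\[
 \sigma^2\int_0^t\!\int_0^t\rho_\varepsilon(s,s')\,ds'\,ds\le\sigma^2t .
\]
An almost sure limit of centred Gaussian vectors is centred Gaussian, and the covariances converge. This proves (b) and (c). \qed

\section{Proof of Proposition \ref{prop-cocycle}}\label{app-smooth}

Suppose first that $\nu>0$ and that $g,w$ are smooth with compact support in $x$. Consider the problem
\[
 \partial_th=\nu\Delta h+H(\nabla h)+\partial_tw,\qquad h(0)=g .
\]
The maximum principle, applied to the directional derivatives of $h$, bounds $|\nabla h(t)|$ by
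\[
 \|\nabla g\|_\infty+\int_0^t\|\nabla\partial_tw(s)\|_\infty\,ds .
\]
On each finite time interval we may therefore replace $H$ by a globally Lipschitz function. The problem then has a unique classical solution with bounded spatial derivatives of order at most two, see \cite[Chapter V]{LSU}.

For every control, It\^o's formula gives
\[
 h(t,x)=\EB\Big[g(X_t)+\int_0^t\big(H(\nabla h)-\alpha_s\cdot\nabla h+\partial_tw\big)(t-s,X_s)\,ds\Big].
\]
Since $H(p)-\alpha\cdot p\ge-L(\alpha)$, formula \eqref{Nsmooth} shows that $h(t,x)\ge J_t(x,\alpha)$. Equality holds for the feedback control $\alpha_s=\nabla H(\nabla h(t-s,X_s))$. This control is admissible, because the feedback is bounded and Lipschitz in the space variable. Hence $h(t)=S_t(g,w)$. The same computation on the time interval $[t,t+s]$ gives \eqref{cocycle}.

In the general case, choose $\nu_n>0$ with $\nu_n\to\nu$, and $g_n\in C_c^\infty(\R^d)$ that are $bl$-convergent to $g$. Define $w_n$ by multiplying $w$ by a smooth cut-off $\zeta(x/n)$ and convolving in time with a mollifier supported in $(0,1/n)$. Then $w_n\to w$ and $\theta_tw_n\to\theta_tw$ in $\W$. Applying Theorem \ref{thm-cont} once on the left of \eqref{cocycle} and twice on the right, we obtain this identity for $g$, $w$ and $\nu$.

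The functions $k_n=S^{(\nu_n)}_t(g_n,w_n)-w_n$ solve
\[
 \partial_tk_n=\nu_n\Delta k_n+H(\nabla k_n+\nabla w_n)+\nu_n\Delta w_n
\]
classically, and converge locally uniformly to $k$. By the stability of viscosity solutions, see \cite[Section 6]{CIL}, $k$ solves the limiting equation. \qed

\end{document}
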